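\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\title{The Gibbons conjecture for Ginzburg-Landau \\ vortices of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\del}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{prop}{Proposition}[section]
\newtheorem*{thm}{Theorem}

\begin{document}
\maketitle

\begin{abstract}
We consider complex valued solutions of the Ginzburg-Landau equation
\[
\Delta u+(1-|u|^2)u=0
\]
on $\RR^n=\RR^2_x\times\RR^{n-2}_z$ such that $|u|\to1$ as $|x|\to\infty$, uniformly in $z$. We prove, in every dimension, that if $u$ has degree $\pm1$ around the axis then it is a straight vortex. No minimality, stability, symmetry or energy bound is assumed. Counterexamples are known for each degree $|d|\ge2$, so Brezis' analogue of the Gibbons conjecture holds exactly when $|d|\le1$.
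\end{abstract}

\section{Introduction}
Let $W(u)=\frac14(1-|u|^2)^2$, $u\in\CC$. The critical points of $\int\frac12|\nabla u|^2+W(u)$ solve the Ginzburg-Landau equation
\begin{equation}
\Delta u+(1-|u|^2)u=0,
\label{GL}
\end{equation}
the simplest model for vortices in superfluids and superconductors. Its basic solution is the planar vortex $U=f(r)e^{i\theta}$, where $f$ increases from $0$ to $1$. We write points of $\RR^n$ as $(x,z)\in\RR^2\times\RR^m$, $m=n-2\ge1$, and call $e^{i\gamma}U(x-p)$ and its conjugate straight vortices.

For real valued $u$, \eqref{GL} is the Allen-Cahn equation. Its one-dimensional solution is determined by its behaviour at infinity: a solution which tends uniformly to $\pm1$ as $x_1\to\pm\infty$ depends only on $x_1$. This was conjectured by Gibbons and proved in \cite{BBG}, \cite{BHM}, \cite{Fa}. Birindelli and Mazzeo \cite{BM} obtained the corresponding theorem in $\HH^n$. Mazzeo and Saez \cite{MS}, who glued these hyperbolic layers together, asked about their analogues for complex valued $u$, and about the asymptotic values which such vortices can take. The scalar uniqueness proofs all rest on the maximum principle, and for vortices a characterization by asymptotic values has been lacking even in flat space.

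The Euclidean question is due to Brezis, see \cite{DPMR}. Suppose that $u$ solves \eqref{GL} on $\RR^n$ and that
\begin{equation}
|u(x,z)|\to1\quad\mbox{as } |x|\to\infty,\mbox{ uniformly in } z.
\label{H}
\end{equation}
Must $u$ be independent of $z$? Any such $u$ has a degree $d$, the winding number of $u(\cdot,z)$ on large circles. D\'avila, del Pino, Medina and Rodiac \cite{DPMR} showed that the answer is no for every $|d|\ge2$, by constructing solutions in $\RR^3$ with $|d|$ intertwined helical filaments. To our knowledge the case of the basic vortex, $|d|=1$, has remained open, even for periodic solutions in $\RR^3$.

More is known in the plane. Mironescu \cite{Mi}, building on \cite{BMR}, proved that a planar solution of degree one with $\int W<\infty$ is $U$ up to symmetries, and this integrability was recently shown to follow from $|u|\to1$ \cite{CWYY}, \cite{LYYYZ}. Stable planar solutions with $|u|\to1$ are classified in \cite{LZ}. Rigidity in higher dimensions has mostly been studied for minimizers, see for example \cite{SS}.

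We settle the remaining cases of Brezis' question. {\it For every $n\ge3$, a solution of \eqref{GL} which satisfies \eqref{H} is constant if $d=0$, and is a straight vortex,
\[
u(x,z)=e^{i\gamma}\,U(x-p)\qquad\mbox{or}\qquad u(x,z)=e^{i\gamma}\,\overline{U(x-p)},
\]
if $d=\pm1$.} The case $d=0$ follows quickly from known results once the asymptotics are established, and the substance is in degree one.

Mironescu's proof uses a Pohozaev identity for a quotient by the vortex, with a multiplier which is singular at a zero of $u$. It cannot be applied slice by slice, since nothing is known about how the zeros vary with $z$. We keep his idea of dividing by $f$, but use a smooth multiplier. The resulting identity contains a Hermitian form on $\RR^2$ with at most one negative direction. We remove this direction for a local average of the slices of $u$ by a topological choice of origin, in the manner of Hersch \cite{He}. The fluctuation of the slices about their average is paid for by the term $\int|\nabla_zu|^2dx$ in the Pohozaev identity. This is a competition between explicit constants, and to win it we need some new inequalities for $f$. The outcome is that $\nabla_zu$ vanishes on average, at a rate which suffices when $n=3$. For $n\ge4$ we add a tilt-excess argument in the spirit of Allard \cite{Al}, cf.\ \cite{Wa} for the Allen-Cahn equation. The small factor there comes from the logarithmic divergence of $\int|\nabla U|^2$.

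The proof uses the translation invariance of the slices, and we do not prove the corresponding statement in $\HH^n$. There the planes orthogonal to the axis are not preserved by any isometries which displace the axis, so a further idea seems to be needed.

\section{The planar vortex}
The profile $f$ is the positive solution of
\[
f''+r^{-1}f'-r^{-2}f+(1-f^2)f=0,\qquad f(0)=0,\quad f(\infty)=1.
\]
It is classical, see \cite{HH} and \cite[Lemma A.1]{GPS}, that $f'>0$, that $f/r$ is a smooth function of $r^2$, and that
\[
\begin{array}{ll}
f=Ar\left(1-\frac18r^2+(\frac{A^2}{24}+\frac1{192})r^4+\calO(r^6)\right),& r\to0,\\[1ex]
f=1-\frac12r^{-2}-\frac98r^{-4}+\calO(r^{-6}),\quad f'=r^{-3}+\calO(r^{-5}),\quad & r\to\infty.
\end{array}
\]
In this section we prove two lower bounds for a quadratic form associated to $f$. A dot denotes differentiation in $t=\log r$, and we set
\[
y=f^2,\qquad b=\dot f/f,\qquad \sigma=r^2(1-y),
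\]
so that
\begin{equation}
\dot y=2by,\qquad \dot b=1-b^2-\sigma,\qquad \dot\sigma=2\sigma-2r^2by.
\label{ode}
\end{equation}
Since $(r^2f'-rf)'=-\sigma f<0$, we have $0<b<1$. Define $\beta$ on $[0,1]$ by $b=\beta(y)$, so $\beta(0)=1$ and $\beta(1)=0$, and let $\kappa=-\beta'(y)=-\dot b/(2by)$.

\begin{prop}
The function $(b-1+y)/r^2$ is continuous and strictly positive on $[0,\infty)$. Moreover,
\[
\sigma\le2(1-b^2)\qquad\mbox{and}\qquad 0\le\kappa\le\tfrac{51}{25}.
\]
\label{pr:ode}
\end{prop}
The inequality $b\ge1-y$ was found by Chen, Liu, Wei and Yang \cite{CLWY}; we obtain it again along the way.
\begin{proof}
Set
\[
c=\frac{by}{(1-y)(1-b)},\qquad e=\frac b{1-y}=b+c(1-b).
\]
We claim that $1<c\le\frac{38}{25}$ on $[0,\infty)$. By \eqref{ode}, $b(1-b)\dot c/c=\dot b+2b(1-b)e$ and $\dot\sigma=2\sigma(1+b-e)$. At a critical point $r>0$ of $c$ we thus have $\dot b=-2b(1-b)e$ and $\sigma=(1-b)(1+b+2be)$. Differentiating once more there gives
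\[
b(1-b)\,\ddot c/c=2(1-3b)e\,\dot b-\dot\sigma=2(1-b)^2h,
\]
where, with $\delta=c-1$,
\[
h=\delta(1-b+10b^2)+6\delta^2b^2(1-b)-3b.
\]
If $-1<\delta\le0$, then $h\le\delta(1-b+4b^2)-3b<0$. If $\delta\ge0.52$, then $h\ge0.52-3.52b+6b^2>0$ for $b\le\frac12$, and $h\ge0.52-3.52b+5.2b^2>0$ for $b\ge\frac12$. So $c$ has no interior minimum with $c\le1$ and no interior maximum with $c\ge\frac{38}{25}$. By the expansions of $f$, $c\to1$ at infinity, while
\[
c=c(0)\left(1+\tfrac1{24}(10c(0)-13)r^2+\calO(r^4)\right),\qquad c(0)=4A^2.
\]
Hence no such extremum occurs at $r=0$ either, and the claim follows. This gives the first assertion, because $b-1+y=(c-1)(1-b)(1-y)$ and $1-b\sim r^2/4$ at $0$.

The function $y(1-b^2)-\frac12\sigma y$ vanishes at $r=0$ and has $t$-derivative $r^2y(b-1+y)>0$, which proves the bound on $\sigma$.

Suppose $\dot b>0$ on some maximal interval $(r_1,r_2)$. Then $0<r_1<r_2<\infty$ and $\ddot b(r_1)\ge0\ge\ddot b(r_2)$. But $\ddot b=2r^2(by+y-1)$ at both endpoints, and $by+y$ increases between them. This contradiction shows that $\kappa\ge0$.

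Since $-\dot b\le1-b^2$ and $y>1-b$, we have $\kappa\le(1+b)/(2b)$, which is at most $2$ when $b\ge\frac13$. Also $\kappa\to1$ at infinity. It therefore remains to bound $\kappa$ at an interior maximum where $b<\frac13$. Put $\omega=(1-y)/(by)=1/(c(1-b))$. Then
\[
\dot\kappa=2\kappa^2y-4b\kappa+r^2(\omega-1),\qquad \dot\omega=2\omega(\kappa y-b)-2.
\]
At the maximum, $2\kappa^2y\ge r^2(1-\omega)$, and so
\[
0\ge\tfrac12\ddot\kappa=r^2\big(\omega(1+\kappa y-b)-2\big)+6\kappa^2by\ge r^2\big(\omega(1+\kappa y-4b)-2+3b\big).
\]
Thus $\kappa y\le c(1-b)(2-3b)-1+4b$. Using $y>1-b>\frac23$, we conclude that
\[
\kappa\le\tfrac{38}{25}(2-3b)-1+\frac{3b}{1-b}\le\tfrac{51}{25}.\qedhere
\]
\end{proof}

For a bounded $\calC^1$ function $w:\RR^2\to\CC$ with $|\nabla w|=\calO(1/r)$, define
\[
Q(w)=\int_{\RR^2}\left(b|\nabla w|^2-V|w|^2\right)dx,\qquad V=b\,\frac{\sigma-\dot b}{r^2}=\calO\big((1+r)^{-4}\big).
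\]
We write $w=\sum w_j(r)e^{ij\theta}$ and $Zw=\dot w-bw$. The real inner product on $\CC$ is denoted by $w\cdot w'$.

\begin{prop}
{\rm (a)} If $w\to0$ at infinity, then
\[
Q(w)\ge-\int\Lambda|w|^2\,dx,\qquad \Lambda=\min\left\{\tfrac7{12},\ \tfrac1{16}+2b\right\}.
\]
{\rm (b)} $Q(U)=0$. If $\int r^{-1}f'w\,dx=0$, then
\[
Q(w)\ge\int\frac{b-1+y}{r^2}|Zw|^2\,dx+2\pi\sum_{|j|\ge2}(j^2-1)\int b|w_j|^2\,dt\ge0.
\]
\label{pr:Q}
\end{prop}
\begin{proof}
(a) Let $H=b-1-\sigma/(4b)$. Expanding $b|\dot w-Hw|^2\ge0$ and integrating by parts gives $Q(w)\ge-\int\Lambda_0|w|^2$, where $r^2\Lambda_0=\frac d{dt}(bH)+bH^2+r^2V$. By \eqref{ode},
\[
\Lambda_0=1-y+b\left(y-\tfrac12\right)+\frac{\sigma(1-y)}{16b}-\frac{(1-b)^2}{r^2}.
\]
Since $1-y<b$ and $\sigma\le4(1-b)$,
\[
\Lambda_0\le1-y+b\left(y-\tfrac12\right)+\tfrac1{16}\sigma y.
\]
Inserting $\sigma\le4(1-b)$ again yields an affine function of $b\in[1-y,1]$, whose values at the endpoints are $\frac12+\frac12y-\frac34y^2\le\frac7{12}$ and $\frac12$. Inserting instead $\sigma=1-b^2+2\kappa by\le1+5b$ yields $\Lambda_0\le\frac1{16}+2b$.

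(b) Both sides split into Fourier modes. With $w=fv$, we have $Zw=f\dot v$ and
\[
b|\dot w|^2-r^2V|w|^2=by\left(|\dot v|^2-|v|^2\right)+\tfrac d{dt}\left(b^2|w|^2\right).
\]
Hence a mode $j\ne0$ contributes $2\pi\int by(|\dot v_j|^2+(j^2-1)|v_j|^2)\,dt$ to $Q$. This is enough for these modes, and shows that $Q(U)=0$.

Now let $w$ be radial, and suppose at first that it vanishes near $0$. We do not yet impose the integral condition. Using $y$ as the variable,
\[
Q(w)=\pi\int_0^1\left(4b^2y^2|v_y|^2-|v|^2\right)dy.
\]
If $\int_0^1h\,dy=0$, then an integration by parts shows that
\begin{multline*}
\int_0^1\left(4y^2(1-y)^2|h_y|^2-|h|^2\right)dy\\
=\int_0^1\Big|2y(1-y)h_y+(1-2y)h+2\int_0^yh\Big|^2dy\ge0.
\end{multline*}
(This is the sharp Poincar\'e inequality for the logistic distribution, cf.\ \cite{BBC}.) Take $h=v-\int_0^1v\,dy$. Since $b^2-(1-y)^2\ge b(b-1+y)$ and $\pi\int_0^1v\,dy=\int r^{-1}f'w\,dx$, we get
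\[
Q(w)\ge\int\frac{b-1+y}{r^2}|Zw|^2\,dx-\frac1\pi\Big|\int r^{-1}f'w\,dx\Big|^2.
\]
Every term here is continuous under $H^1$ perturbations supported in the unit disc. Points have zero capacity, so the inequality holds for all radial $w$.
\end{proof}

\section{Vortex filaments}
The rest of the paper is devoted to the proof of the following result.

\begin{thm}
Let $u:\RR^2\times\RR^m\to\CC$, $m\ge1$, be a solution of \eqref{GL} which satisfies \eqref{H} and has degree $d$. If $d=0$, then $u$ is constant. If $d=1$, then $u=e^{i\gamma}U(x-p)$ for some $\gamma\in\RR$ and $p\in\RR^2$. If $d=-1$, the same holds for $\overline u$.
\end{thm}

We first upgrade \eqref{H} to a decay estimate. Next we derive an identity on each slice $\RR^2\times\{z\}$, and combine it with \S2 to show that $\nabla_zu$ vanishes on average. Finally we compare $u$ with straight vortices to show that $\nabla_zu$ vanishes identically. The notation $\lesssim$ hides constants which may depend on $u$.

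\subsubsection*{Asymptotics at infinity}
Since $\Delta|u|^2\ge2|u|^2(|u|^2-1)$, the Keller-Osserman bound gives $|u|\le1$, so all derivatives of $u$ are bounded. A solution of modulus one is constant, hence by compactness $\nabla u\to0$ as $r=|x|\to\infty$, uniformly in $z$. Fix $R_0\ge8$ so that for $r\ge R_0$,
\[
u=\rho e^{i\Phi},\qquad \rho\ge\tfrac34,\qquad \Phi=d\,\theta+\varphi,
\]
with $\varphi$ single valued. The current $j(u)=\operatorname{Im}(\overline u\nabla u)$ is divergence free on $\RR^n$, and equals $\rho^2\nabla\Phi$ in this region.

For $X=(x,z)$, let $B_X$ be the ball of radius $r/4$ about $X$. Let $[h]_X$ be $r^{1/2}$ times the $\calC^{0,1/2}$ seminorm of $h$ on $B_X$, and set $\|h\|_X=\sup_{B_X}|h|+[h]_X$.

We shall use two linear estimates. Suppose $\rho e^{i\Phi}$ and $\tilde\rho e^{i\tilde\Phi}$ are entire solutions with $\rho,\tilde\rho\ge\frac34$ on a ball $B(Y,s)$, $s\ge1$. Then $w=\rho-\tilde\rho$ satisfies
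\[
-\Delta w+\left(\rho^2+\rho\tilde\rho+\tilde\rho^2-1+|\nabla\Phi|^2\right)w=\tilde\rho\left(|\nabla\tilde\Phi|^2-|\nabla\Phi|^2\right).
\]
The coefficient of $w$ is bounded and exceeds $\frac12$. The maximum principle and the interior gradient estimate give
\begin{equation}
|w(Y)|+|\nabla w(Y)|\lesssim\sup_{B(Y,s)}\left||\nabla\Phi|^2-|\nabla\tilde\Phi|^2\right|+s^{-4}\sup_{B(Y,s)}|w|.
\label{amp}
\end{equation}
Next suppose that $\Delta\Psi=-\dv E$ on $\RR^n$, where $E$ and $\nabla\Psi$ are bounded and Lipschitz. By Liouville's theorem, $\nabla\Psi$ agrees up to a constant with the singular integral $-\nabla\Delta^{-1}\dv E$. If also $E=\calO(r^{-9/4})$ and $\nabla\Psi\to0$ as $r\to\infty$, this integral converges at infinity and the constant is zero. The Schauder estimate then gives
\begin{equation}
\|\nabla\Psi\|_X\lesssim\sup_{|X'-X|\le r/3}\|E\|_{X'}+\int_{\RR^n}\frac{|E(x',z')|\,dx'dz'}{(r+|x'|+|z-z'|)^n}.
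\label{pot}
\end{equation}

\begin{prop}
For any $d$, $\ \|\nabla\varphi\|_X+(1-\rho)+|\nabla\rho|\lesssim r^{-2}$ when $r\ge2R_0$.
\label{pr:decay}
\end{prop}
\begin{proof}
Let $\chi(r)$ be a cutoff which vanishes for $r\le R_0$ and equals $1$ for $r\ge2R_0$. Fix $x_0$ with $|x_0|=2R_0$ and set
\[
\Psi=\chi\varphi+(1-\chi)\varphi(x_0,z),\qquad E=j(u)-d\,\chi\nabla\theta-\nabla\Psi.
\]
Then $\Delta\Psi=-\dv E$, the fields $E$ and $\nabla\Psi$ are bounded and Lipschitz, and $E=(\rho^2-1)\nabla\Phi$ for $r\ge2R_0$. For $k\ge0$, let $a_k$ and $e_k$ be the suprema of $[\nabla\Psi]_X$ and $[E]_X$ over $2^k\le r\le2^{k+1}$. Both are $\calO(2^{k/2})$. Applying \eqref{amp} to $u$ and its translates, we find that for large $k$,
\[
e_k\le\delta_k\left(a_{k-1}+a_k+a_{k+1}+2^{-k}\right),\qquad\delta_k\to0.
\]
In the other direction, the singular integral representation gives
\[
[\nabla\Psi]_X\lesssim\sup_{|X'-X|\le r/3}[E]_{X'}+r\int_{|Y-X|\ge r/3}\frac{|E(Y)-E(X)|}{|Y-X|^{n+1}}\,dY.
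\]
Let $r\sim2^k$ and $l\ge k$. Join $X$ and $Y\in B(X,2^l)$ by radial segments to the cylinder $|x|=2^l$. The part of this ball where $|x|\le2^i$ has relative volume $\calO(4^{i-l})$. So the mean of $|E-E(X)|$ on the ball is at most a constant times
\[
4^{-l}+\sum_{i\le l+2}4^{i-l}e_i+\sum_{k\le i\le l+2}e_i.
\]
Summing against $2^{k-l}$ gives $a_k\lesssim2^{-k}+\sum_i2^{-|i-k|}e_i$. Therefore, for every $\delta>0$,
\[
a_k\le C_\delta2^{-k}+\delta\sum_i2^{-|i-k|}a_i.
\]
For small $\delta$ the operator on the right is a contraction, both on sequences which are $\calO(2^{k/2})$ and on those which are $\calO(2^{-3k/4})$. Iterating, we obtain $a_k\lesssim2^{-3k/4}$.

Since $\nabla\Psi\to0$, it follows that $\|\nabla\Phi\|_X\lesssim r^{-3/4}$. Apply \eqref{amp} with the constant solution $1$ and with the translates of $u$. This gives $\|1-\rho\|_X\lesssim r^{-3/2}$, so $\|E\|_X\lesssim r^{-9/4}$. Now \eqref{pot} yields $\|\nabla\varphi\|_X\lesssim r^{-2}$, and one more use of \eqref{amp} bounds $1-\rho$ and $\nabla\rho$.
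\end{proof}

This already settles the case $d=0$, since the energy in any ball of radius $L$ is then $\calO(L^{n-2})$. The $\eta$-ellipticity theorem of Bethuel, Brezis and Orlandi \cite{BBO} states that for each $a>0$ there is an $\eta>0$ such that a solution with $|u|\le1$ and energy at most $\eta L^{n-2}\log L$ in a ball of large radius $L$ satisfies $|u|\ge1-a$ at the centre. Hence $|u|\equiv1$ and $u$ is constant. From now on we assume, after conjugating if necessary, that $d=1$.

\subsubsection*{An identity on each slice}
For $q\in\RR^2$, define the following functions of $z$, all integrals being over $\RR^2$:
\[
K=\int|\nabla_zu|^2\,dx,\qquad \Pi_i=\int\del_{x_i}u\cdot\nabla_zu\,dx,
\]
\[
J^q=\int\left((x-q)\cdot\nabla_xu-\beta(|u|^2)u\right)\cdot\nabla_zu\,dx=J^0-q_1\Pi_1-q_2\Pi_2.
\]
They are bounded and continuous by Proposition~\ref{pr:decay}. In $J^0$ and $\Pi_i$ the integrand is $\calO((1+r)^{-1}|\nabla_zu|)$. Splitting at $r=T$ bounds these integrals by $C(\sqrt{K\log T}+1/T)$ for any $T\ge2$, so in particular
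\begin{equation}
|J^0|+|\Pi_i|\lesssim K^{3/7}.
\label{crude}
\end{equation}
Multiplying \eqref{GL} by $\del_{x_i}u$ and integrating in $x$ gives $\dv\Pi_i=0$. Here and below, equations in $z$ hold in the sense of distributions. Thus $\dv J^q$ does not depend on $q$.

Given $p\in\RR^2$, a subscript $p$ indicates that an object from \S2 has been centred at $p$. For $s\in[0,1]$ set
\[
\Xi_p(x,s)=\int_{y_p}^s\left(b_p-\beta(s')\right)ds'.
\]
As a function of $s$, this vanishes to second order at $y_p$, and $0\le\del_s^2\Xi_p\le\frac{51}{25}$.

\begin{prop}
For every fixed $p$,
\begin{multline}
K+\dv J^0+Q_p(u)+\int\left(b_p+\tfrac12\right)\left(|u|^2-y_p\right)^2dx\\
+\int b_p|\nabla_zu|^2\,dx=\frac12\Delta_z\int\Xi_p(x,|u|^2)\,dx.
\label{slice}
\end{multline}
\end{prop}
\begin{proof}
Write $s=|u|^2$ and drop the subscript $p$. Multiply \eqref{GL} by $x\cdot\nabla_xu$ and integrate over $r\le R$. By Proposition~\ref{pr:decay} the boundary term tends to $-\pi$, so
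\[
2\int W(u)\,dx-\pi+K+\dv\int(x\cdot\nabla_xu)\cdot\nabla_zu\,dx=0.
\]
Multiplying instead by $-bu$ gives
\[
\int\left(b|\nabla_xu|^2+b|\nabla_zu|^2-\tfrac12s\Delta b-bs(1-s)\right)dx=\frac12\Delta_z\int b(s-y)\,dx.
\]
It follows from \eqref{ode} that $V=\frac12\Delta b+1-y+b(1-2y)$, hence
\[
2W-\tfrac12s\Delta b-bs(1-s)=\left(b+\tfrac12\right)(s-y)^2-Vs+\left(\tfrac12-\left(b+\tfrac12\right)y^2\right).
\]
Add the two identities. The last bracket has integral $\pi$, as one sees by taking $u=U_p$ and using $Q(U)=0$. Finally,
\[
\tfrac12\nabla_z\big(b(s-y)\big)=\tfrac12\nabla_z\Xi(x,s)+\beta(s)\,u\cdot\nabla_zu,
\]
and the last term accounts for the second part of $J^0$.
\end{proof}

\subsubsection*{The balancing argument}
The first two terms of \eqref{slice} do not involve $p$. We may therefore average in $z$ first and choose $p$ afterwards. Let $\ell=\frac{10}{17}$, and let $G$ be the function on $\RR^m$ with Fourier transform $(1+|\xi|^2/(2\ell))^{-1}$. It is positive, radial and exponentially decaying, lies in $W^{1,1}$, and satisfies
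\begin{equation}
\tfrac12\Delta G=\ell(G-\delta_0),\qquad\int G=1,\qquad\int\zeta_a\zeta_{a'}G(\zeta)\,d\zeta=\ell^{-1}\delta_{aa'}.
\label{G}
\end{equation}
For fixed $z$, let $\langle\,\cdot\,\rangle$ denote the average over the slices $z+\zeta$ with respect to $G(\zeta)\,d\zeta$. Define
\[
\hat u=\langle u\rangle,\qquad D(z)=\Big\langle\int|u-u(\cdot,z)|^2\,dx\Big\rangle,\qquad\calE=\tfrac{17}{29}D-\dv(G*J^0).
\]
The function $\calE(z)$ is bounded and continuous. All that matters about the coefficient of $D$ is that $\frac7{12}<\frac{17}{29}<\ell$.

\begin{prop}
There is an $R_1$ such that for every $z$ one can find $p=p(z)$ with $|p|\le R_1$, $\int(r^{-1}f')_p\,\hat u\,dx=0$ and
\[
\calE(z)\ge G*K(z)+Q_p(\hat u)+\frac1{400}\left(D(z)+\Big\langle\int(|u|^2-y_p)^2\,dx\Big\rangle\right).
\]
Every term on the right is nonnegative.
\label{pr:main}
\end{prop}
\begin{proof}
The weight $r^{-1}f'(r)G(\zeta)$ has integral $2\pi$ on $\RR^n$, and $\nabla u\to0$ at infinity. Hence
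\[
\frac1{2\pi}\int(r^{-1}f')_p\,\hat u\,dx-u(p,z)\longrightarrow0\qquad\mbox{as }|p|\to\infty,
\]
uniformly in $z$. As a function of $p$, this integral therefore has winding number one on a fixed large circle, and vanishes at some point $p$ inside. For this $p$, which we again drop from the notation, $Q(\hat u)\ge0$ by Proposition~\ref{pr:Q}(b).

Write $u_0=u(\cdot,z)$. On each slice $u-\hat u=\calO(r^{-2})$, so by Proposition~\ref{pr:Q}(a),
\[
\langle Q(u)\rangle=Q(\hat u)+\langle Q(u-\hat u)\rangle\ge Q(\hat u)-\int\Lambda\,\langle|u-u_0|^2\rangle\,dx.
\]
Here we used that $\langle|u-\hat u|^2\rangle\le\langle|u-u_0|^2\rangle$. Put $s=|u|^2$ and $s_0=|u_0|^2$, so that $|u-u_0|^2\ge\frac14(s-s_0)^2$. Convolve \eqref{slice} with $G$, use \eqref{G}, and discard the term $b|\nabla_zu|^2$. We obtain
\[
\tfrac7{12}D-\dv(G*J^0)\ge G*K+Q(\hat u)+\Big\langle\int I\,dx\Big\rangle,
\]
where, with $\mu=\frac14(\frac7{12}-\Lambda)\ge0$,
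\[
I=\left(b+\tfrac12\right)(s-y)^2-\ell\big(\Xi(x,s)-\Xi(x,s_0)\big)+\mu(s-s_0)^2.
\]

Let $\tau=|s-y|$ and $\tau_0=\max\{\tau-|s-s_0|,0\}$. Since $\Xi\ge0$, $\Xi(x,y)=0$ and $|\del_s\Xi|\le\frac{51}{25}|s-y|$, we have $\ell(\Xi(x,s)-\Xi(x,s_0))\le\frac35(\tau^2-\tau_0^2)$. Minimizing over $\tau_0$,
\[
I\ge\left(b+\tfrac12\right)\tau^2-\tfrac35(\tau^2-\tau_0^2)+\mu(\tau-\tau_0)^2\ge\Big(b+\frac12-\frac{0.36}{0.6+\mu}\Big)\tau^2.
\]
If $b\ge\frac18$, the coefficient is at least $\frac1{40}$. If $b\le\frac18$, then $\mu\ge\frac18-\frac b2$, so
\[
\left(b+\tfrac12\right)(0.6+\mu)\ge0.3625+0.475b-\tfrac12b^2\ge0.3625,
\]
and the coefficient is at least $\frac1{400}$. Since also $\frac{17}{29}-\frac7{12}>\frac1{400}$, the proof is complete.
\end{proof}

\subsubsection*{Averaging along the axis}
Let $\eta=e^{-|z|/L}$, so that $e^{-|\zeta|/L}\le\eta(z+\zeta)/\eta(z)\le e^{|\zeta|/L}$. We have
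\[
|u(x,z+\zeta)-u(x,z)|^2\le\int_0^1|\zeta\cdot\nabla_zu(x,z+\tau\zeta)|^2\,d\tau.
\]
The function $Ge^{|\zeta|/L}$ is radial, and its second moments tend to those of $G$. So as $L\to\infty$,
\[
\int\eta D\le(\ell^{-1}+o(1))\int\eta K,\qquad\int\eta K\le(1+o(1))\int\eta\,G*K.
\]
Now $G*K\le\calE$ and $\frac{17}{29}\ell^{-1}=\frac{289}{290}<1$. When we integrate the definition of $\calE$ against $\eta$, the term involving $D$ can thus be absorbed. This proves that for all large $L$ and all $q$,
\begin{equation}
\int\eta\,\calE\,dz\lesssim\frac1L\int\eta\,|J^q|\,dz.
\label{cacc}
\end{equation}
Taking $q=0$ and using \eqref{crude} and H\"older's inequality, we arrive at the following estimate.
\begin{prop}
For all large $L$, $\ \int_{|z|<L}\calE\,dz\lesssim L^{m-7/4}$.
\label{pr:avg}
\end{prop}
In particular, $\calE\equiv0$ and $\nabla_zu\equiv0$ when $n=3$. In higher dimensions we must replace \eqref{crude} by a quadratic estimate with a small constant.

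\subsubsection*{Comparison with a straight vortex}
Let $g^R_q(z)$ be the infimum over $\gamma$ of the $\calC^2$ norm of $u-e^{i\gamma}U_q$ on $\{|x|<R\}\times B(z,R)$.

\begin{prop}
For each $R$ there is a $C_R$ such that $g^R_{p(z)}(z)\le C_R\sqrt{\calE(z)}$ for all $z$.
\label{pr:loc}
\end{prop}
\begin{proof}
We may assume that $\e=\sqrt{\calE(z)}$ is small, and constants in this proof may depend on $R$. Use polar coordinates centred at $p=p(z)$, and let $v=\hat u/f$. By Proposition~\ref{pr:main},
\[
\Big\langle\int|u-\hat u|^2\,dx\Big\rangle+\int|\hat u-u(\cdot,z)|^2\,dx+\int(|\hat u|^2-y)^2\,dx+Q(\hat u)\lesssim\e^2.
\]
In particular $\hat u$, being Lipschitz, is uniformly close to $u(\cdot,z)$. By Proposition~\ref{pr:Q}(b), there is a circle of radius $\varrho\in[R_0+R_1,R_0+R_1+1]$ on which $v$ has degree one, $|v|^2=1+\calO(\e)$ in $L^2$, and
\[
v=v_{-1}e^{-i\theta}+v_0+v_1e^{i\theta}+\calO(\e)
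\]
uniformly. The Fourier coefficients of $|v|^2$ show that
\[
|v_{-1}|^2+|v_0|^2+|v_1|^2-1,\qquad v_1\overline v_{-1},\qquad v_1\overline v_0+v_0\overline v_{-1}
\]
are all $\calO(\e)$. If $v_{-1}$ or $v_0$ were the largest coefficient, the other two would be $\calO(\sqrt\e)$ and the degree would be $-1$ or $0$. So $v_1$ is the largest, and then $v=e^{i\gamma}e^{i\theta}+\calO(\e)$ on this circle.

Proposition~\ref{pr:Q}(b) also gives $Z\hat u=f\dot v=\calO(\e)$ in $L^2$ of any fixed disc. Integrating along rays from the circle, we find that $\hat u-e^{i\gamma}U_p=\calO(\e)$ in $L^1$ of such a disc. (The Cauchy-Schwarz inequality loses a factor $1/r$, which is integrable.) Since $G$ is locally bounded below, $u-e^{i\gamma}U_p=\calO(\e)$ in $L^1(\{|x|<R+1\}\times B(z,R+1))$. This difference solves a linear elliptic system with smooth bounded coefficients, so interior estimates finish the proof.
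\end{proof}

The choice $p(z)$ may be irregular, and we replace it by a smooth centre. Identify $\RR^2$ with $\CC$, and for $\varrho\ge2(R_0+R_1)$ set
\[
P_\varrho(z)=\frac1{i\pi\varrho}\int_{\varrho<r<2\varrho}\varphi\,e^{i\theta}\,dx.
\]
By Proposition~\ref{pr:decay}, $|P_\varrho|\le R_2$ for some $R_2\ge R_1$ independent of $\varrho$. Clearly $|\nabla P_\varrho|^2\lesssim\int_{\varrho<r<2\varrho}|\nabla_zu|^2dx$. For $u=U_p$ one has $\varphi=\operatorname{Im}\log(1-p/x)$, and so $P_\varrho=p$. Let $P$ be the mean of $P_\varrho$ over $N$ consecutive dyadic values of $\varrho$. The annuli are disjoint, so by the Cauchy-Schwarz inequality and Proposition~\ref{pr:loc},
\begin{equation}
|P|\le R_2,\qquad|\nabla P|\lesssim\sqrt{K/N},\qquad|P(z)-p(z)|\le C_N\sqrt{\calE(z)}.
\label{P}
\end{equation}
The constants hidden in $\lesssim$ will never depend on $N$.

We also need to propagate the comparison away from the axis. For a bounded function $g\ge0$ on $\RR^m$, write
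\[
S_rg(z)=\int g\big(z+(1+r)\zeta\big)\,(1+|\zeta|)^{-m-3/2}\,d\zeta.
\]

\begin{prop}
There is a $T$ such that for all $|q|\le R_2$, with $g=g_q^{8T}$,
\[
\left|(x-q)\cdot\nabla_xu-\beta(|u|^2)u\right|+(1+r)|\nabla_zu|\lesssim\frac{S_rg(z)}{1+r}\qquad\mbox{on }\RR^n.
\]
\label{pr:far}
\end{prop}
\begin{proof}
Add a positive constant to $g$, to be sent to $0$ at the end. The function $S_rg(z)$ changes by at most a bounded factor on $B(X,r/2)$. Comparing kernels, we also have $S_sg\lesssim(s/r)^{3/2}S_rg$ for $s\ge r\ge1$, and hence for all $s\ge0$ and $r\ge1$,
\begin{equation}
\int\frac{S_sg(z')\,dz'}{(r+s+|z-z'|)^n}\lesssim\frac{S_{r+s}g(z)}{(r+s)^2}\lesssim\frac{S_rg(z)}{r^2}.
\label{conv}
\end{equation}
Let $T$ be large compared with $R_0$ and $R_2$. For $r\ge T/2$ put $\psi=\Phi-\theta_q$ and $w=\rho-f_q$, and define
\[
\calN=\sup_{r\ge T}\ \frac{r^2}{S_rg(z)}\Big(\|\nabla\psi\|_X+\sup_{B_X}|w|\Big).
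\]
This is finite by Proposition~\ref{pr:decay}. The supremum over $T\le r\le4T$ is at most $C_T$, by the definition of $g$. For $r\ge2T$, \eqref{amp} gives
\begin{equation}
|w|+|\nabla w|\lesssim\calN r^{-3}S_rg(z)\qquad\mbox{on }B_X.
\label{w}
\end{equation}
Extend $\psi$ from $r\ge2T$ to a function $\Psi$ on $\RR^n$ as in the proof of Proposition~\ref{pr:decay}, with $T$ in place of $R_0$. Set $E=j(u)-j(U_q)-\nabla\Psi$, so that $\Delta\Psi=-\dv E$. For $r\le2T$ we have $|E|\le C_TS_rg$. For $r\ge2T$,
\[
E=(\rho^2-f_q^2)\nabla\theta_q+(\rho^2-1)\nabla\psi,
\]
and by \eqref{w} and Proposition~\ref{pr:decay} the norm $\|\cdot\|_X$ of this expression is $\lesssim\calN r^{-7/2}S_rg(z)$. Thus \eqref{pot} and \eqref{conv} yield
\[
\|\nabla\psi\|_X\lesssim\left(C_T+T^{-3/2}\calN\right)r^{-2}S_rg(z),\qquad r\ge4T.
\]
The implicit constants here and in \eqref{w} are independent of $T$, so $\calN\le C_T+CT^{-1}\calN$. Fixing $T$ large, we get $\calN\lesssim1$.

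The left side of the asserted inequality vanishes for $u=e^{i\gamma}U_q$, and $\beta$ is Lipschitz. For $r\ge2T$ it is therefore $\lesssim r(|\nabla\psi|+|w|+|\nabla w|)$, and for $r\le2T$ it is controlled directly by $S_rg$.
\end{proof}

\subsubsection*{The excess argument}
We can now prove that $\calE\equiv0$ when $m\ge2$. Suppose not. For a function $h$ on $\RR^m$, write
\[
|h|_s=\Big(s^{-m}\int_{|z|<s}|h|^2\,dz\Big)^{1/2}.
\]
By Proposition~\ref{pr:avg}, $s^{3/4}|\sqrt\calE|_s\to0$. Hence there are arbitrarily large $L$ such that this quantity attains its maximum over $[L,\infty)$ at $s=L$. Set $\e=|\sqrt\calE|_L>0$. Since $G*K\le\calE$,
\begin{equation}
|\sqrt\calE|_s+|\sqrt K|_s+\sqrt N\,|\nabla P|_s\lesssim\e(L/s)^{3/4},\qquad s\ge L.
\label{scale}
\end{equation}
Let $q$ be the mean of $P$ on $\{|z|<L\}$, and split
\[
J^q(z)=\sum_i(P_i(z)-q_i)\Pi_i(z)+J^{P(z)}(z).
\]

Consider the first term. By Proposition~\ref{pr:decay}, with the cutoff $\chi$ used there,
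\[
\Pi_i=\int\chi\,\del_{x_i}\theta\,\nabla_z\varphi\,dx+Y_i,\qquad|Y_i|\lesssim\int\frac{|\nabla_zu|}{(1+r)^2}\,dx\lesssim\sqrt K.
\]
The first integral is curl free in $z$, while $\Pi_i$ is divergence free. Let $\Pi_i'$ be the projection of $Y_i$ onto divergence free fields, defined by splitting $Y_i$ into its parts on $\{|z|<2s\}$ and on the dyadic annuli outside. This projection is bounded on $L^2$ and has kernel $\calO(|z|^{-m})$, so
\[
|\Pi_i'|_s\lesssim\sum_{k\ge1}|Y_i|_{2^ks}\lesssim\e(L/s)^{3/4}.
\]
The field $\Pi_i-\Pi_i'$ is harmonic, and $|\Pi_i-\Pi_i'|_s\to0$ by \eqref{crude} and \eqref{scale}, so it vanishes. Thus $|\Pi_i|_s\lesssim\e$. By \eqref{scale} and the Poincar\'e inequality on dyadic balls, $|P-q|_s\lesssim s\e N^{-1/2}$ for $s\ge L$.

For the second term, let $M$ be the Hardy-Littlewood maximal operator on $\RR^m$, and set
\[
\lambda=L+|z|,\qquad\nu=M|\nabla P|+\e N^{-1/2}+C_NL^{-3/4}M\sqrt\calE,
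\]
where $C_N\ge1$ is as in \eqref{P}. The mean of $|P-P(z)|$ on $B(z,s)$ is $\lesssim sM|\nabla P|(z)$. We use this for $s\le\lambda$, and for larger $s$ we sum the Poincar\'e inequality over dyadic radii between $\lambda$ and $s$, using \eqref{scale}. In both cases the mean is $\lesssim\lambda^{3/4}s^{1/4}\nu(z)$. By Proposition~\ref{pr:loc} and \eqref{P}, the function $g=g^{8T}_{P(z)}$ satisfies
\[
g(z')\lesssim C_N\sqrt{\calE(z')}+|P(z')-P(z)|,
\]
and therefore $S_rg(z)\lesssim\lambda^{3/4}(1+r)^{1/4}\nu(z)$. Insert Proposition~\ref{pr:far} into the definition of $J^{P(z)}$, using the Cauchy-Schwarz inequality on $r\le\lambda$ and both pointwise bounds on $r\ge\lambda$. This gives
\begin{multline*}
|J^{P(z)}(z)|\lesssim\sqrt K\Big(\int_{r\le\lambda}\frac{(S_rg)^2}{(1+r)^2}\,dx\Big)^{1/2}+\int_{r\ge\lambda}\frac{(S_rg)^2}{r^3}\,dx\\
\lesssim\lambda\,\nu\,(\sqrt K+\nu).
\end{multline*}
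The maximal theorem gives $|Mh|_s\lesssim\sup_{s'\ge s}|h|_{s'}$. Hence $|\nu|_s\lesssim\tau\e$ for $s\ge L$, where $\tau=N^{-1/2}+C_NL^{-3/4}$.

Combining the two terms, $\int_{|z|<s}|J^q|\lesssim s^{m+1}(\tau+\tau^2)\e^2$ for all $s\ge L$. Substituting this in \eqref{cacc}, we conclude that
\[
\e^2\le C(\tau+\tau^2)\,\e^2,
\]
with $C$ independent of $N$ and $L$. Taking first $N$ and then $L$ large gives a contradiction.

Thus $\calE\equiv0$ in every dimension. By Proposition~\ref{pr:main}, $K\equiv0$, so $u$ is independent of $z$. By Proposition~\ref{pr:loc}, $u=e^{i\gamma}U(x-p)$. This proves the Theorem. \qed

\end{document}
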